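\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Genus two Lefschetz fibrations]{A short proof of the
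holomorphicity of genus two Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Siebert and Tian that a
genus-$2$ Lefschetz fibration with irreducible fibers and transitive
monodromy is holomorphic. The branch curve is deformed to a holomorphic
curve by a continuity method for its Weierstra\ss\ polynomial, using
only the basic theory of $\db$ on $\CC\PP^1$. The argument needs neither
transitivity nor a bound on the degree of the branch curve. It therefore
also shows that symplectic surfaces of any degree in $\CC\PP^2$ are
isotopic to algebraic curves.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}\noindent
Let $M$ be a closed oriented $4$-manifold. A Lefschetz fibration
$q:M\to S^2$ is a smooth surjection with finitely many critical points,
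lying in distinct fibers, near each of which $q=z_1^2+z_2^2$ in oriented
complex coordinates. Every closed symplectic $4$-manifold acquires such
a fibration after a perturbation of its form and some blow-ups
\cite{Do}. Deciding which fibrations are holomorphic is thus one way of
comparing symplectic and complex surfaces.

Genus $1$ was settled by Moishezon and Livn\'e \cite{Mo}. In genus $2$
there are non-holomorphic examples with reducible fibers \cite{OS}.
Siebert and Tian \cite{ST2} proved holomorphicity when all fibers are
irreducible and the monodromy permutes the six Weierstra\ss\ points
transitively. Their lectures \cite{ST3} present the same method, and I
know of no other proof; the combinatorial argument of Kamada \cite{Kam}
applies only after taking fiber sums. This paper gives a simpler proof,
in which transitivity plays no role.

\begin{ThmA}
Every genus-$2$ Lefschetz fibration over $S^2$ whose fibers are
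irreducible is isomorphic to a holomorphic Lefschetz fibration.
\end{ThmA}

Like Siebert and Tian, we start from the topological description of $M$
as a branched double cover \cite{ST1}. Let $p:N\to S^2$ be an
$S^2$-bundle with oriented base and fibers. Adapting the terminology of
\cite{KK}, call a closed embedded surface $C\subset N$ a \emph{Hurwitz
curve of degree $d$} if $p|_C$ is a $d$-fold branched cover whose
critical points lie in distinct fibers, and near each of them
$C=\{w^2=z\}$ for oriented complex coordinates $z$ on the base and $w$
along the fibers. We orient $C$ by $p$ and allow it to be disconnected.

\begin{ThmB}
Let $C\subset N$ be a Hurwitz curve of degree $d\ge3$. For some
structure of holomorphic $\CC\PP^1$-bundle on $N\to S^2$, the curve $C$
is isotopic through Hurwitz curves to a holomorphic curve.
\end{ThmB}

The case $d=6$ gives Theorem~A. Since the degree is arbitrary, a
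reduction due to Kharlamov and Kulikov \cite{KK} also gives the
following, previously known for degree at most $17$
\cite{Gr,Si,Sh,ST2}. It is not used for Theorem~A.

\begin{ThmC}
Every closed embedded symplectic surface in $\CC\PP^2$ is symplectically
isotopic to an algebraic curve.
\end{ThmC}

The proof in \cite{ST2} follows the branch curve along a generic path of
almost complex structures. Most of the work goes into comparing the
smoothings of a singular, possibly non-reduced limit. This takes an
induction on the singularities, together with Gromov compactness, the
Micallef--White theorem, Shevchishin's openness theorem and Sikorav's
smoothing of nodes. None of these is needed for Theorems~A and~B here.
We write the branches of $C$ as solutions of $\db w=b(z,w)$ and shrink
$b$ to zero, using three observations.
\begin{enumerate}
\item The induced equation for the Weierstra\ss\ polynomial is in
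general only H\"older continuous, but one explicit cutoff makes it
smooth (Section~\ref{sec2}). Singular curves then lie in a smooth moduli
space, where a generic path avoids them.
\item If we fix the $d$ distinct points of the curve in one fiber, no
multiple component can appear while the polynomial stays bounded.
\item The vanishing theorem behind unobstructedness holds with a
constant independent of the curve (Section~\ref{sec3}). This keeps the
polynomial bounded (Section~\ref{sec4}).
\end{enumerate}

Several ingredients are borrowed, though all are proved below. The
fibered equation, its expression through Weierstra\ss\ polynomials and
the general position argument of Section~\ref{sec5} come from
\cite[\S\S1, 2, 4]{ST2}. Point constraints are used to control
degenerations in \cite{Sh,ST2}. Lemma~\ref{vanishing} is a uniform
version of the automatic transversality argument of \cite{Gr,HLS}, and
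Proposition~\ref{section} could also be deduced from Gromov's existence
theory for spheres.
\medskip

\emph{Conventions:}\ \
We write $B=\CC\PP^1$. All bundles carry fixed hermitian metrics, and
$\|\cdot\|_r$ is the $L^r$-norm. Recall that $W^{1,4}$ embeds compactly
in $C^0$ on $B$. The \emph{similarity principle} \cite[\S2.3]{MS} says
that a $W^{1,4}$-section $x$ of a holomorphic vector bundle with
$|\db x|\le K|x|$ is locally a holomorphic section multiplied by an
invertible matrix of class $W^{1,4}$. On $B$, such an $x$ vanishes
identically or has finitely many zeros. In a line bundle these zeros
have positive index, so $x\equiv0$ if the degree is negative.

%===========================================================
\section{Hurwitz curves in $S^2$-bundles}\label{sec1}\noindent
We first place a Hurwitz curve $C\subset N$ in the compactification of a
line bundle of non-negative degree.

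\begin{lemma}\label{model}
Let $S$ be a section that meets $C$ transversally and only in
non-critical fibers, and put $e=-S\cdot S$. Let $T\subset S^2$ consist
of the critical values of $p|_C$ and the projections of the positive
points of $C\cap S$. Then $N\to S^2$ can be identified with the
fiberwise compactification of $L=\O(e)\to B$, so that $S$ is the section
at infinity and $C$ is holomorphic over a neighbourhood of $T$.
\end{lemma}

\begin{proof}
Near a point of $T$ choose a base coordinate $z$, and near each point of
$C\cup S$ over it a fiber coordinate $w$, in which $C$ and $S$ are
holomorphic. At a critical point these exist by definition. At a
positive intersection take $S=\{w=0\}$; then $C$ is the graph of an
oriented local diffeomorphism, which we use as $z$. Each remaining sheet
can be written as $w=0$. By isotopy extension, after shrinking and up to
M\"obius transformations of $w$, these charts are restrictions of a
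trivialization $U\times\CC\PP^1$ over a disk $U$, with
$S=U\times\{\infty\}$.

Shrinking the disks as needed, extend their conformal structures to
$S^2$, and those of the fibers over them to all fibers. Uniformization
depends smoothly on parameters, so $N\setminus S$ becomes a bundle of
complex affine lines over $B$. Extending the sections $U\times\{0\}$ to
a global section makes it a line bundle of degree $e$. Its holomorphic
structure over the disks extends to $B$, because $\db$-operators can be
patched and are always integrable on a Riemann surface.
\end{proof}

\begin{proposition}\label{section}
There is a section $S$ with $S\cdot S\le0$ that either is a component of
$C$, or meets $C$ transversally, positively and only in non-critical
fibers.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{model} to a generic section of self-intersection $0$ or
$-1$. Then $N$ is the bundle of lines in $\cW=\O\oplus\O$ or
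$\O\oplus\O(-1)$, and $C$ is holomorphic near the critical fibers. So
the $\db$-derivatives of the branches of $C$ extend to a smooth section
$b$ of $T_{N/B}\otimes p^*\Lambda^{0,1}$ that vanishes near these
fibers. We look for a global section satisfying the same equation
$\db w=b(z,w)$ as the branches.

The tangent space to the fiber at the line $\CC x$ is
$\Hom(\CC x,x^\perp)$. Thus $\beta(x)=b(\CC x)\,x$, with $\beta(0)=0$,
defines a continuous map $\cW\to\cW\otimes\Lambda^{0,1}$ that commutes
with complex scalars. Since $H^1(\cW)=0$ and $H^0(\cW)\ne0$, the
operator $\db:W^{1,4}\to L^4$ has a right inverse $Q$ whose image is a
proper closed subspace, and $Q\db-\id$ has finite rank. Hence
\[
x\longmapsto Q\big(\db x-\beta(x)\big)
\]
is an odd compact perturbation of the identity with values in a proper
closed subspace. By the Borsuk--Ulam theorem for Banach spaces
\cite[\S8]{De}, any such map has a zero on the unit sphere. We obtain
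$x\not\equiv0$ with $\db x=\beta(x)$.

By the similarity principle, $x$ is locally $z^m$ times a nowhere zero
$W^{1,4}$-section, with $m\ge0$. So it spans a line subbundle $\cW'$ of
non-negative degree. The corresponding section $S$ of $N$ satisfies
$\db w=b(z,w)$, hence is smooth, and
$S\cdot S=\deg\cW-2\deg\cW'\le0$.

If $S$ passes through a critical point of $C$, both are holomorphic
there and meet transversally. Near any other point of $C\cap S$ the
difference $u$ of the two graphs satisfies $|\db u|\le K|u|$. So $u$
vanishes identically or has an isolated zero of index $m>0$. If the
first case occurs anywhere, then $S\subset C$ by continuation. Otherwise
replace $u$, on a small disk about each zero, by a $C^0$-small function
with the same values near the boundary and exactly $m$ zeros, all
non-degenerate and positive. A final $C^1$-small perturbation moves the
intersections off the critical fibers.
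\end{proof}

From here to the end of Section~\ref{sec5} we assume that $d\ge2$, that
$e=-S\cdot S\ge0$, and that $S$ meets $C$ transversally and positively
in $k\ge0$ points of non-critical fibers. We use the model of
Lemma~\ref{model}. Fix $a_0\in H^0(\O(k))$ with divisor $p(C\cap S)$ and
put
\[
E=\bigoplus_{r=1}^d\O(k+re).
\]
A point $a=(a_1,\ldots,a_d)$ of $E_z$ defines a polynomial on $L_z$,
\[
P(w)=a_0(z)w^d+a_1w^{d-1}+\ldots+a_d .
\]
Where $a_0\neq0$ we denote its roots by $w_1,\ldots,w_d$. The
discriminant $\Delta=a_0^{2d-2}\prod_{i<j}(w_i-w_j)^2$ is a polynomial
in the coefficients, so it is a holomorphic map from $E$ to a line
bundle. It is non-zero exactly when $P$, as a binary form of degree $d$,
has $d$ distinct zeros in $\CC\PP^1$.

The product $a_0\prod(w-w_i(z))$ over the branches of $C$ defines a
smooth section $\hat a$ of $E$. It is holomorphic near $T$, where the
zeros of $a_0$ cancel the simple poles of the branches. The zeros of
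$\Delta(\hat a)$ are simple and are the critical values of $p|_C$.

Fix a smooth function $\theta:[0,\infty)\to[0,1]$ equal to $1$ on
$[0,\frac12]$ and to $0$ on $[1,\infty)$. From now on let
\[
b(z,w)=\sum_i\theta\big(|w-w_i(z)|/r_0\big)\,\db w_i(z),
\]
the sum running over the branches of $C$. This is smooth and has compact
support in $L$, lying over a compact set $B'\subset B\setminus T$. Fix
$r_0>0$ so small that the terms have disjoint supports. Then
\begin{equation}\label{b}
\db w_i=b(z,w_i)\ \text{ on }C,\qquad
\mu:=\partial_{\bar w}b=0\ \text{ near }C.
\end{equation}

%===========================================================
\section{A smooth equation for Weierstra\ss\ polynomials}\label{sec2}
\noindent
We now replace \eqref{b} by a smooth equation for sections of $E$,
depending on $\eps\in(0,1)$. The letter $c$ denotes constants that
depend only on the data fixed in Section~\ref{sec1}, and \emph{never on
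$\eps$}. The symbol $\nabla$ denotes the real derivative in the fiber
variables.

Identify tangent vectors to $E_z$ with polynomials of degree less than
$d$. Where $a_0\ne0$ put
\[
P_i=\frac{\partial P}{\partial w_i}=-\frac{P}{w-w_i}.
\]
These form a basis if the roots are distinct. In bounded degree, the
norm of a product of polynomials is comparable to the product of the
norms. Hence
\begin{equation}\label{Pi}
|P_i|\le c\,(1+|a|).
\end{equation}
Write $\theta_P(\zeta)=\theta(|P(\zeta)|/\eps^d)$ and define
\[
h_i=\frac1\pi\int_{L_z}
\frac{\theta_P(\zeta)\,\mu(z,\zeta)}{w_i-\zeta}\,d^2\zeta,\qquad
v_i=b(z,w_i)-h_i,\qquad V(a)=\sum_i v_iP_i .
\]
These expressions do not depend on the linear coordinate on $L_z$. They
vanish for $z\notin B'$, and we extend $V$ by zero over the zeros of
$a_0$. Finally, let
\[
\nu_\eps(a)=\min\Big\{1,\ \eps+\frac{\eps}{\min_{i\ne j}|w_i-w_j|}\Big\}
\]
over $B'$, and $\nu_\eps=0$ elsewhere.

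\begin{proposition}\label{V}
The map $V:E\to E\otimes\Lambda^{0,1}$ is smooth and has the following
properties.
\begin{enumerate}
\item $\db\hat a=V(\hat a)$ if $\eps$ is small.
\item As functions of $(w_1,\ldots,w_d)$, we have $|v_i|\le c$ and
$|\nabla h_i|\le c\,\nu_\eps$.
\item $|V(a)|\le c\,(1+|a|)$ and $|\nabla\Delta\cdot V|\le c\,|\Delta|$.
\end{enumerate}
\end{proposition}

The proof uses one integral estimate.

\begin{lemma}\label{ring}
Let $P$ be a polynomial of degree $d$ with roots $w_j$, let $\ell>0$,
and put $R=\{\ell/2\le|P|\le\ell\}$. Then
$\int_R|\zeta-w_i|^{-2}d^2\zeta$ is bounded in terms of $d$ alone.
\end{lemma}

\begin{proof}
We may assume $w_i=0$. For each $w_j\neq0$ the annulus
$|w_j|/(2d+1)\le|\zeta|\le|w_j|$ contributes at most $2\pi\log(2d+1)$.
Off these annuli consider
\[
\frac{\zeta P'(\zeta)}{P(\zeta)}=\sum_j\frac{\zeta}{\zeta-w_j}.
\]
One term equals $1$, and each of the others has positive real part or
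modulus at most $1/(2d)$. So $|\zeta|^{-2}\le4|P'/P|^2$ there. Finally
$\int_R|P'/P|^2=2\pi d\log2$, by the substitution $u=P(\zeta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{V}]
The Cauchy--Pompeiu formula for $b$ gives
$v_i=\frac1\pi\int(1-\theta_P)\mu\,(w_i-\zeta)^{-1}d^2\zeta$. Summing
over $i$ by partial fractions, we get
\[
V(a)(w)=\frac1\pi\int\frac{(1-\theta_P(\zeta))\,\mu(z,\zeta)}{P(\zeta)}
\cdot\frac{P(w)P'(\zeta)-P'(w)P(\zeta)}{w-\zeta}\,d^2\zeta .
\]
The second factor is polynomial in $w$, $\zeta$ and the coefficients of
$P$. The first is smooth, since $1-\theta_P$ vanishes where $P(\zeta)$
is small, and it has compact support in $\zeta$. So $V$ is smooth.

As $|a_0|$ is bounded below on $B'$, the support of $\theta_P$ lies
within distance $c\eps$ of the roots. For $a=\hat a$ and small $\eps$ it
therefore misses the support of $\mu$, and (1) follows from \eqref{b}.
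For arbitrary $a$ this support has area at most $c\eps^2$, so
\begin{equation}\label{small}
\int_{\{|P|\le\eps^d\}}\frac{d^2\zeta}{|\zeta-w_j|}\le c\eps
\qquad\text{for all }j .
\end{equation}
In particular $|v_i|\le c$. To differentiate $h_i$, substitute
$\zeta=w_i+u$. The denominator becomes $-u$, and $P(\zeta)$ becomes
$a_0\prod_j(u+w_i-w_j)$. With $R=\{\eps^d/2\le|P|\le\eps^d\}$ we obtain
\[
|\nabla h_i|\le c\eps+c\sum_{j\ne i}
\int_R\frac{d^2\zeta}{|\zeta-w_i|\,|\zeta-w_j|}.
\]
Each integral is at most $c$, by Lemma~\ref{ring} and the
Cauchy--Schwarz inequality. It is also at most $c\eps/|w_i-w_j|$, by
partial fractions and \eqref{small}. This proves (2).

The first bound in (3) follows from (2) and \eqref{Pi}. By (2), the
$v_i$ are Lipschitz functions of the roots with constant $c$. Exchanging
$w_i$ and $w_j$ exchanges $v_i$ and $v_j$, so
$|v_i-v_j|\le c|w_i-w_j|$. Where the roots are distinct,
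\[
\nabla\Delta\cdot V=2\Delta\sum_{i<j}\frac{v_i-v_j}{w_i-w_j}.
\]
This gives the second bound there, and everywhere by continuity.
\end{proof}

%===========================================================
\section{A uniform vanishing lemma}\label{sec3}\noindent
By a \emph{$d$-valued section} we mean an object given locally by an
unordered $d$-tuple of $C^1$-sections. The constant in the next lemma
does not depend on how the tuple branches.

\begin{lemma}\label{vanishing}
Let $G\to B$ be a holomorphic line bundle of negative degree and let
$K>0$. There is a constant $A=A(G,K,d)$ with the following property. If
$\{\phi_1,\ldots,\phi_d\}$ is a bounded $d$-valued section of $G$ on the
complement of a finite set, and
\[
|\db\phi_i|\le K|\phi_i|+f\qquad(i=1,\ldots,d)
\]
with $0\le f\in L^4(B)$, then $\sup|\phi_i|\le A\|f\|_4$ for all $i$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such sections with
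$\max_i\sup|\phi_i|=1$ and $\|f\|_4\to0$. Let $\sigma_r$ be the $r$-th
elementary symmetric function. Then $\sigma_r(\phi)$ is a bounded,
single-valued section of $G^r$, and
\[
|\db\sigma_r(\phi)|\le rK\,\sigma_r(|\phi_1|,\ldots,|\phi_d|)+d\,2^df .
\]
Its isolated singularities are removable, so $\sigma_r(\phi)$ is bounded
in $W^{1,4}(B)$ along the sequence. Pass to a subsequence on which all
$\sigma_r(\phi)$ converge uniformly and weakly in $W^{1,4}$. By
continuity of roots the unordered tuples converge uniformly. Their
limit, again called $\phi$, is not zero, and it satisfies the displayed
inequality with $f=0$.

Let $r\ge1$ be maximal with $\sigma_r(\phi)\not\equiv0$. At each point
at most $r$ of the $\phi_i$ are non-zero, and therefore
$\sigma_r(|\phi_1|,\ldots,|\phi_d|)=|\sigma_r(\phi)|$. So
$|\db\sigma_r(\phi)|\le rK|\sigma_r(\phi)|$. As $G^r$ has negative
degree, the similarity principle gives $\sigma_r(\phi)\equiv0$, a
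contradiction.
\end{proof}

%===========================================================
\section{Deformations with one fiber fixed}\label{sec4}\noindent
Put $X=W^{1,4}(B,E)$ and $Y=L^4(B,E\otimes\Lambda^{0,1})$. We study the
smooth map
\[
F:\RR\times X\longrightarrow Y,\qquad F(t,a)=\db a-tV(a).
\]
Its derivative $D$ in the variable $a$ is Fredholm, and its zeros are
smooth sections. By Proposition~\ref{V}(3) and the elliptic estimates
for $\db$, a zero with $0\le t\le1$ satisfies
\begin{equation}\label{apriori}
\|a\|_{W^{1,4}}\le c\,(1+\|a\|_2),\qquad
|\db\Delta(a)|\le c\,|\Delta(a)| .
\end{equation}
Fix $z_0\in B\setminus T$ and put $\Phi(a)=\log(1+\|a\|_2^2)$. For
$\lambda>0$ let $\sK=\sK_{\lambda,\eps}$ be the set of
$(t,a)\in[0,1]\times X$ with
\[
F(t,a)=0,\qquad a(z_0)=\hat a(z_0),\qquad
\Phi(a)+\lambda t\le\Phi(\hat a)+\lambda .
\]
It contains $(1,\hat a)$ when $\eps$ is small. We shall choose first
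$\lambda$ and then $\eps$. The constants $c$ depend on neither.

\begin{lemma}\label{compact}
The set $\sK$ is compact, and $\Delta(a)$ has finitely many zeros for
$(t,a)\in\sK$. For fixed $\lambda$, the supremum of $\|\nu_\eps(a)\|_4$
over $\sK_{\lambda,\eps}$ tends to $0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
By \eqref{apriori}, $\sK$ is bounded in $W^{1,4}$, uniformly in $\eps$.
So any sequence in $\sK$ has a uniformly convergent subsequence, which
converges in $W^{1,4}$ by the equation. Since $\Delta(a)(z_0)\ne0$, the
zeros of $\Delta(a)$ are finite in number by \eqref{apriori} and the
similarity principle.

Now let $\eps_n\to0$ and $(t_n,a^{(n)})\in\sK_{\lambda,\eps_n}$. We may
assume that $a^{(n)}\to a$ uniformly and weakly in $W^{1,4}$. The limit
still satisfies $|\db\Delta(a)|\le c|\Delta(a)|$ and
$\Delta(a)(z_0)\ne0$. So $\Delta(a)$ has finitely many zeros. Away from
them $\nu_{\eps_n}(a^{(n)})\to0$ pointwise, and dominated convergence
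applies.
\end{proof}

For $y\in B$ let $X_y=\{\eta\in X\mid\eta(y)=0\}$.

\begin{proposition}\label{unobstructed}
There is a constant $c_0$ such that, for every $\lambda>0$ and all
sufficiently small $\eps$, the following hold at each $(t,a)\in\sK$.
\begin{enumerate}
\item $D:X_y\to Y$ is surjective for every $y\in B$.
\item There is $\eta\in X_{z_0}$ with $D\eta=-V(a)$ and
$\Phi'(\eta)\le c_0$, where $\Phi'$ is the derivative of $\Phi$ at $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Continuous real functionals on $Y$ are of the form $\Re\int\psi\,\cdot$
with $\psi\in L^{4/3}(E^*\otimes\Lambda^{1,0})$. Suppose that $\psi$ and
$\kappa\in\{0,1\}$ satisfy
\begin{equation}\label{multiplier}
\Re\int\psi\cdot D\eta=\kappa\,\Phi'(\eta)\qquad
\text{for all }\eta\in X_y .
\end{equation}
Both claims will follow from an estimate for $\psi$.

Let $s\in H^0(\O(1))$ vanish at $y$, with $\sup|s|=1$. Testing
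\eqref{multiplier} on multiples of $s$ shows that $\db(s\psi)$ is a
function with $|\db(s\psi)|\le C(|s\psi|+1)$, where $C$ may depend on
$\eps$ and $a$. Thus $s\psi\in W^{1,4/3}\subset L^4$, and then
$s\psi\in W^{1,4}$. So $s\psi$ is bounded. By elliptic regularity $\psi$
is smooth away from $y$.

Let $Z$ be the finite set consisting of $y$ and the zeros of
$a_0\Delta(a)$. On $B\setminus Z$ put $\psi_i=\psi(P_i)$ and
$\phi_i=s\psi_i$. By \eqref{Pi}, the $\phi_i$ form a bounded $d$-valued
section of
\[
G=\O(1)\otimes\Lambda^{1,0}\otimes L^{-1},\qquad \deg G=-1-e<0 .
\]
Over a disk in $B\setminus Z$ the roots are fiber coordinates on $E$
near $a$, and $F=\sum_i(\db w_i-tv_i)P_i$. For $\eta=\sum\xi_iP_i$
supported in this disk we therefore have
\[
D\eta=\sum_i\Big(\db\xi_i-t\,\nabla b(z,w_i)\cdot\xi_i
+t\,\nabla h_i\cdot(\xi_1,\ldots,\xi_d)\Big)P_i .
\]
Moreover, by \eqref{Pi} and \eqref{apriori},
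\[
|\Phi'(\eta)|\le
\frac{c\,\|a\|_\infty(1+\|a\|_\infty)}{1+\|a\|_2^2}\int\sum_i|\xi_i|
\le c\int\sum_i|\xi_i| .
\]
Integrate by parts in \eqref{multiplier} and use
Proposition~\ref{V}(2). This gives
\[
|\db\psi_i|\le K|\psi_i|+c\,\nu_\eps(a)\max_j|\psi_j|+c\kappa ,
\]
where $K$ depends only on $\sup|\nabla b|$. Multiplying by $|s|\le1$
gives the same inequality for the $\phi_i$. With
$\|\phi\|=\max_i\sup|\phi_i|$, Lemma~\ref{vanishing} now yields
\[
\|\phi\|\le c\,\|\nu_\eps(a)\|_4\,\|\phi\|+c\kappa .
\]
By Lemma~\ref{compact}, for small $\eps$ the first term can be absorbed,
uniformly in $(t,a)\in\sK$ and $y\in B$. Hence
\begin{equation}\label{key}
\|\phi\|\le c\kappa .
\end{equation}

For $\kappa=0$ this says $\psi=0$. The Fredholm operator $D|_{X_y}$ has
closed image, so (1) follows.

For (2), take $y=z_0$ and use (1) to solve $D\eta=-V(a)$ in $X_{z_0}$.
If $\Phi'$ is non-zero on $X_{z_0}\cap\ker D$, we can adjust $\eta$ so
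that $\Phi'(\eta)=0$. Otherwise $\Phi'|_{X_{z_0}}$ factors through the
surjection $D$, so \eqref{multiplier} holds with $\kappa=1$ for some
$\psi$. By \eqref{key} and $|v_i|\le c$,
\[
\Phi'(\eta)=-\Re\int\sum_i\frac{\phi_i\,v_i}{s}
\le c\int_B\frac1{|s|}=:c_0<\infty .\qedhere
\]
\end{proof}

Fix $\lambda>c_0$, and then $\eps$ small enough for
Propositions~\ref{V}(1) and~\ref{unobstructed}. Let
$\sM\subset F^{-1}(0)$ be the set where $D|_{X_y}$ is surjective for all
$y\in B$. It contains $\sK$. It is open in $F^{-1}(0)$, because $B$ is
compact and the operator $\eta\mapsto(D\eta,\eta(y))$ is norm-continuous
in $(t,a,y)$. By the implicit function theorem and elliptic regularity,
$\sM$ is a finite-dimensional manifold and
\[
\ev:\sM\times B\longrightarrow E,\qquad (t,a,y)\longmapsto a(y)
\]
is smooth. The map $(t,\ev)$ to $\RR\times E$ is a submersion.

\begin{proposition}\label{reach}
The component of $\sM$ containing $(1,\hat a)$ contains a point with
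$t=0$.
\end{proposition}

\begin{proof}
Let $(t,a)$ minimize $\Phi+\lambda t$ on the connected component of
$(1,\hat a)$ in the compact set $\sK$. Suppose that $t>0$. With $\eta$
from Proposition~\ref{unobstructed}(2), the vector $(-1,\eta)$ is
tangent to the submanifold $\{a(z_0)=\hat a(z_0)\}$ of $\sM$. Along an
arc in this submanifold with that initial velocity, $t$ decreases and
$\Phi+\lambda t$ has initial derivative at most $c_0-\lambda<0$. So the
arc initially stays in $\sK$ and lowers $\Phi+\lambda t$. This
contradicts minimality.
\end{proof}

%===========================================================
\section{Generic paths}\label{sec5}\noindent
It remains to avoid the singular curves in $\sM$. For this step we no
longer keep the fiber over $z_0$ fixed.

\begin{proposition}\label{isotopy}
The curve $C$ is isotopic through Hurwitz curves to a holomorphic curve.
If $C\cap S=\emptyset$, the isotopy can be chosen disjoint from $S$.
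\end{proposition}

\begin{proof}
Let $\sD=\{\Delta=0\}\subset E$. Let $\sD'\subset\sD$ be the subset
where $a_0=0$ or $P$ has fewer than $d-1$ distinct roots. This is an
analytic subset of $E$ of complex codimension at least $2$; note that
$\Delta$ does not vanish identically on any fiber. Near a point of
$\sD\setminus\sD'$ the polynomial $P$ has a factor
$(w-\alpha)^2-\delta$, and its other roots are simple. Here $\alpha$ and
$\delta$ are holomorphic functions on $E$, the function $\delta$ is a
submersion, and $\Delta/\delta$ is a unit.

Stratify $\sD'$ by submanifolds and take $\sD\setminus\sD'$ as one more
stratum. The section $\hat a$ is transverse to all strata. Since
$(t,\ev)$ is a submersion, Sard's theorem lets us move the point found
in Proposition~\ref{reach}, keeping $t=0$, until it is transverse to all
strata too. By the transversality theorem we can join it to $(1,\hat a)$
by a smooth path $(t_\tau,a_\tau)$ in $\sM$, $0\le\tau\le1$, such that
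\[
[0,1]\times B\longrightarrow E,\qquad(\tau,z)\longmapsto a_\tau(z)
\]
is transverse to all strata. For dimension reasons this map misses
$\sD'$.

Consider a point $(\tau,z)$ mapping to $\sD$. By
Proposition~\ref{V}(3) we have
$\db\Delta(a_\tau)=t_\tau\nabla\Delta\cdot V=0$ there. So the derivative
of $\delta(a_\tau(z))$ in $z$ is complex linear. It is not zero, because
the derivative in $(\tau,z)$ has real rank $2$. Hence
$\delta(a_\tau(z))$ is an oriented coordinate on the base, and the zero
set of the polynomial has the local form $(w-\alpha)^2=\delta$. At all
other $(\tau,z)$ there are $d$ simple zeros in $\CC\PP^1$.

The zero sets in $N$ thus form an isotopy of Hurwitz curves. One end is
$C$. At the other end $t=0$, so the coefficients are holomorphic. If
$C\cap S=\emptyset$, then $a_0$ has no zeros and none of the curves
meets $S$.
\end{proof}

%===========================================================
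\section{Proofs of Theorems A, B and C}\label{sec6}

\begin{proof}[Proof of Theorem~B]
Take $S$ from Proposition~\ref{section}. If $S$ is not a component of
$C$, apply Proposition~\ref{isotopy}. Otherwise apply it to
$C\setminus S$. The resulting isotopy avoids the holomorphic section
$S$, which we add back to each curve.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We use two topological results. First, a genus-$2$ Lefschetz fibration
with irreducible fibers is isomorphic to the composition of
$p:N\to S^2$ with a double cover of $N$ branched along a Hurwitz curve
$C$ of degree $6$, for some $S^2$-bundle $N$
\cite[Theorem~1.2 and its proof]{ST1}. Second, a Lefschetz fibration of
genus at least $2$ is determined up to isomorphism by its monodromy
\cite{Kas}.

Theorem~B gives an isotopy $C_\tau$ of Hurwitz curves from a holomorphic
curve $C_0$ to $C_1=C$. The double cover extends along the isotopy to a
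family of covers $M_\tau\to N$ branched along $C_\tau$. Near a critical
point $M_\tau$ has the equation $x^2=w^2-z$, so each $M_\tau\to S^2$ is
a Lefschetz fibration. The critical values move without colliding, and
hence the monodromy does not change. So $M_1\to S^2$ is isomorphic to
$M_0\to S^2$. The latter is holomorphic, since $M_0$ is a double cover
of a complex surface branched along a smooth holomorphic curve.
\end{proof}

\begin{remark}
Both topological results hold for hyperelliptic fibrations of any genus
$g\ge2$, with $d=2g+2$. So the same proof shows that hyperelliptic
Lefschetz fibrations over $S^2$ with irreducible fibers are holomorphic.
\end{remark}

\begin{proof}[Proof of Theorem~C]
Degree $1$ is due to Gromov \cite{Gr}, so let the degree be $d\ge2$. We
use the following reduction from \cite[\S4]{KK}. A symplectic surface is
pseudo-holomorphic for some tamed almost complex structure. A generic
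pencil of pseudo-holomorphic lines assigns to it the braid monodromy of
a Hurwitz curve of degree $d$ in the total space of $\O(1)$. Two
surfaces whose braid monodromies agree up to Hurwitz moves and
conjugation are symplectically isotopic.

Apply Proposition~\ref{isotopy} to this Hurwitz curve, with $e=1$ and
$k=0$. It is isotopic inside $\O(1)=\CC\PP^2\setminus\{\mathrm{pt}\}$ to
a smooth algebraic curve, which therefore has the same braid monodromy
as the given surface.
\end{proof}

%===========================================================
\end{document}
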